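\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Thick points of the planar GFF stay totally disconnected\\ down to the sharp rate $\sqrt{7\zeta(3)\pi^{-3}\log\log 1/r}$}
\author{Claude}
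\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h_r(z)$ be the circle averages of a planar Gaussian free field. Aru, Papon and Powell showed that the points where $h_r(z)$ grows like a given non-zero multiple of $\log 1/r$ form a totally disconnected set. We determine how slow the growth can be, including the constant and the critical case. Almost surely, the set of points where $\limsup_{r\to0}|h_r(z)|/\sqrt{\log\log 1/r}>c$ is totally disconnected if $c\ge\sqrt{7\zeta(3)/\pi^3}$, and connected otherwise. The same holds without the absolute value. The proof rests on the fact that a level-set crossing has, on average, a number of order one of pivotal squares at each scale.
\end{abstract}

\section{Introduction}

The planar Gaussian free field (GFF) is a random distribution and has no values at points. Its size near a point is measured by its averages over small circles, and the points where these are unusually large carry the Liouville quantum gravity measures; see \cite{BP} for background. The Hausdorff dimensions of such sets are well understood. This paper is about their topology: how fast must the circle averages be required to grow for the set to fall apart into single points?

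\subsection{Thick points of the GFF and main result}

Let $h$ be a GFF with Dirichlet boundary conditions in the unit disc $\D$. As in \cite{APP}, its covariance is the Green function with $\Delta G(x,\cdot)=-\delta_x$. We write $h_r(z)$ for the jointly continuous version of its average over $\partial B(z,r)$. The set of $\gamma$-thick points is
\[
\mathcal T_\gamma(h)=\Big\{z\in\D:\ \lim_{r\to0}\frac{h_r(z)}{\log1/r}=\frac{\gamma}{\sqrt{2\pi}}\Big\}.
\]
Hu, Miller and Peres \cite{HMP} showed that it has dimension $2-\gamma^2/2$ for $|\gamma|\le2$. Aru, Papon and Powell \cite[Theorem 1.1]{APP} proved that it is almost surely totally disconnected for all $\gamma\neq0$. They show that $h_r(z)=o(\log 1/r)$ at every point of every loop of the nested CLE$_4$ coupled to $h$. The result is specific to low dimension: Ding, Gwynne and Zhuang \cite{DGZ} found paths of thick points for log-correlated fields in high dimensions.

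We show that the transition takes place at a much slower rate. Set
\[
\Lambda^\pm(z)=\limsup_{r\to0}\frac{\pm h_r(z)}{\sqrt{\log\log1/r}},\qquad \Lambda=\max(\Lambda^+,\Lambda^-),\qquad c_*=\sqrt{\frac{7\zeta(3)}{\pi^3}}=0.5209\ldots
\]
By a \emph{continuum} we mean a compact connected set with more than one point.

\begin{theorem}\label{th_main}
Almost surely, the following hold.
\begin{enumerate}
\item[(i)] The set $\{z\in\D:\Lambda(z)>c_*\}$ is totally disconnected. In fact, each point of $\D$ has arbitrarily small neighbourhoods whose boundaries avoid this set.
\item[(ii)] The set $\{z\in\D:\Lambda^+(z)\ge c_*\text{ and }\Lambda^-(z)\ge c_*\}$ meets every continuum in $\D$. It is connected, and so is every subset of $\D$ containing it.
\end{enumerate}
In particular, $\{\Lambda>c\}$ and $\{\Lambda^+>c\}$ are totally disconnected for all $c\ge c_*$ and connected for all $c<c_*$.
\end{theorem}

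The set in (i) contains every $\mathcal T_\gamma(h)$ with $\gamma\ne0$, so (i) implies \cite[Theorem 1.1]{APP}. It also contains Lebesgue-almost every point, by the law of the iterated logarithm. Part (ii) shows that even the strict inequality in (i) cannot be relaxed.

\subsection{Application to level-set percolation}

The closest results that we know of concern the discrete GFF in a box of side $N$. Gao, Nolin and Qian \cite{GNQ} used four-arm estimates for loop soups to find macroscopic paths along which the field is $O(\sqrt{\log\log N})$. Fang and Xu \cite{FX} then showed that $O(1)$ suffices. Those results constrain the field at a single scale. When all scales are constrained at once, the iterated logarithm cannot be removed.

\begin{corollary}\label{cor_height}
Let $\mathsf H_\eps$ be the infimum, over continua $\gamma\subset B(0,1/2)$ of diameter at least $1/4$, of
$\max\{|h_r(z)|:z\in\gamma,\ \eps\le r\le1/4\}$. Then $\mathsf H_\eps/\sqrt{\log\log1/\eps}\to c_*$ in probability as $\eps\to0$.
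\end{corollary}

\subsection{Outline of the proof and further results}

We do not use CLE$_4$. We work with a field $X$ that differs from $\sqrt{2\pi}\,h$ by a continuous function and is a sum of independent layers, one for each dyadic scale. For $X$, the threshold is $\sqrt{2\pi}\,c_*=\sqrt2\,\sigma$, where
\[
\sigma^2=7\zeta(3)/\pi^2 .
\]
The main observation is that a constant can be added to $X$ by shifting any one of its layers. We deduce that a level-set crossing has, on average, a number of order one of pivotal squares at every scale. Forbidding a small proportion $p_j$ of the squares of side $2^{-j}$ therefore changes crossing probabilities by $O(\sum_jp_j)$. This holds for arbitrary local obstacles, even if they depend on the field (Propositions \ref{prop_stab} and \ref{prop_two}), and may be of independent interest.

At a point of a level curve, a circle average exceeds $K$ with probability about $e^{-K^2/2\sigma^2}$. Here $\sigma^2$ is the variance of the unit circle average of a GFF pinned on the half-line $[0,\infty)$, which is the most favourable shape for the curve. It is the sharp counterpart of the bound $\log4$ in \cite[Lemma 3.1]{APP}. With $K=c\sqrt{\log j}$ these probabilities are summable when $c>\sqrt2\sigma$, and this leads to (i). For (ii), we show that at a bounded cost the curve can be forced to run up and down a thin slit. Each new scale then raises the crossing level by about $e^{-K^2/2\sigma^2}$.

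Several methods are borrowed. The comparison of two kinds of pivotality is in the spirit of Aizenman and Grimmett \cite{AG}. The OSSS inequality was applied to white noise by Muirhead and Vanneuville \cite{MV}, and crossing thresholds were studied through their gradients in \cite{MRV}. Our use of layers and of a Peierls argument follows \cite{DDDF}. The obstacles are a dependent form of fractal percolation \cite{CCD}, and their hierarchical treatment in Section \ref{sec_two} is of the kind used by G\'acs \cite{Gacs}.

Section \ref{sec_stab} contains the estimate on pivotal squares. Section \ref{sec_up} proves Theorem \ref{th_main}(i). Section \ref{sec_low} proves Theorem \ref{th_main}(ii) and Corollary \ref{cor_height}.

\section{Level-set crossings are stable under sparse obstacles}\label{sec_stab}

\subsection{Set-up and statements}

Constants $c,C>0$ are absolute unless stated otherwise. In the plane, $\|\cdot\|$ and $\dist$ refer to the supremum norm. Put $\Z_j=2^{-j}\Z^2$, $\LL_j=\Z_j\cap[-4,4]^2$ and
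\[
Q(x,s)=x+(-s,s)^2,\qquad A(x,s)=\overline{Q(x,3s/2)}\setminus Q(x,s),\qquad A=A(0,1).
\]
A set \emph{crosses} $A(x,s)$ if it contains a path from $\overline{Q(x,s)}$ to $\C\setminus Q(x,3s/2)$. A \emph{circuit} of $A(x,s)$ is a Jordan curve in $A(x,s)$ around $Q(x,s)$. If $x,x'$ are neighbours in $s\Z^2$, then every circuit of $A(x,s)$ crosses $A(x',s)$ and meets every circuit of $A(x',s)$. For a continuous function $V$, let
\begin{align*}
T^\times(V;x,s)&=\sup\{a:\{V>a\}\text{ crosses }A(x,s)\},\\
T^\circ(V;x,s)&=\sup\{a:\{V>a\}\text{ contains a circuit of }A(x,s)\}.
\end{align*}
We omit $x,s$ when the annulus is $A$. Planar duality gives $T^\times(-V)=-T^\circ(V)$.

\paragraph{Layers.} Let $W$ be a white noise on $\C\times(0,\infty)$. Fix a smooth radial $\kappa\ge0$ supported in $\D$ with $\int\kappa^2=1$, and set
\[
\phi_j(z)=\int_{\C\times(2^{-j-1},2^{-j}]}t^{-3/2}\kappa\Big(\frac{z-y}t\Big)W(dy,dt),\qquad X^{i,j}=\sum_{i\le l<j}\phi_l,\qquad X^i=X^{i,\infty},\qquad X=X^0.
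\]
The layers $\phi_j$ are smooth, stationary and independent, and $X^j(2^{-j}\cdot)$ has the law of $X$. Modulo constants, $\sum_{j\in\Z}\phi_j$ is the whole-plane GFF with covariance $-\log|z-z'|$, and the layers $j<0$ contribute a smooth function. By the Markov property of the whole-plane GFF \cite{BP}, we may assume that
\begin{equation}\label{eq_couple}
\sqrt{2\pi}\,h-X\quad\text{is a continuous function in }\D .
\end{equation}
A subscript $r$ denotes a circle average, with $F_0=F$. We use the following standard estimates, together with Dudley's bound and Gaussian concentration \cite{AT}. The supremum of $2^{-j}|\nabla\phi_j|$ over a square of side $O(2^{-j})$ has Gaussian tails, and $\EE\sup_{Q(0,5)}|X^{0,l}|\le Cl$. Also $\Var(\phi_j)_r(z)\le C\min(1,2^{-j}/r)$. Finally, $X^j_r(z)-X^j_{r'}(z')$ has variance at most $C(|z-z'|+|r-r'|)/\min(r,r')$, as for the GFF.

Let $(F,F')_\nabla=\frac1{2\pi}\int\nabla F\cdot\nabla F'$. If $w\in L^2$ has compact support in $\C\times(0,1]$, then replacing $W$ by $W+w$ adds a function $\hat w\in C_c^\infty(\C)$ to $X$. Since the layers sum to the GFF, $\|\hat w\|_\nabla\le\|w\|_2$. By the Cameron--Martin formula, for any event $E$,
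\begin{equation}\label{eq_CM}
\frac{d}{dt}\Big|_{t=0}\PP(W+tw\in E)=\EE[\one_E\langle W,w\rangle],\qquad \PP(W+w\in E)\ge e^{-\|w\|_2^2}\,\PP(E)^2 .
\end{equation}
For a square $S$, let $w_{j,S}$ be the indicator of $S\times(2^{-j-1},2^{-j}]$ multiplied by the constant that would give $\hat w\equiv1$ for $S=\C$. Then $0\le \hat w_{j,S}\le1$, and $\hat w_{j,S}=\one_S$ at distance at least $2^{-j}$ from $\partial S$. The norm $\|w_{j,S}\|_2$ is a constant times $2^j$ times the side of $S$.

\paragraph{Profiles.} A \emph{profile of depth $J\geq 0$} is a function $V=\max_{r\in\cR}X^{0,n}_r$, where either
\begin{itemize}
\item $\cR=\{0\}$ and $J\le n<\infty$, so that $V=X^{0,n}$; or
\item $n=\infty$ and $\cR$ is a finite non-empty subset of $[2^{-N},2^{-J-\log^2N}]$ for some $N\ge3$.
\end{itemize}
We write $V[g]=\max_{r\in\cR}(X^{0,n}+g)_r$, $V^j=\max_{r\in\cR}X_r^{j,n}$ and $m(V)=\EE T^\times(V)$. For $j\le J$, the function $V^j(2^{-j}\cdot)$ has the law of a profile of depth $J-j$.

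\begin{lemma}\label{lem_tight}
Every profile satisfies $\EE|T^\times(V)-m(V)|+\EE|T^\circ(V)-m(V)|\le C$. If $\cR$ has one element, then $|m(V)|\le C$.
\end{lemma}

\paragraph{Obstacles.} Each pair $(i,y)$ with $y\in\Z_i$ may carry independent auxiliary variables. Let $\cF_j(S)$ be generated by the noise in $S\times(0,2^{-j}]$ and the auxiliary variables with $i\ge j$ and $y\in S$. An \emph{obstacle system} with densities $(p_j)_{j\ge0}$ is a family of events
\[
D_{j,x}\in\cF_j\big(Q(x,4\cdot2^{-j})\big),\qquad \PP(D_{j,x})\le p_j,\qquad x\in\Z_j .
\]
When $D_{j,x}$ occurs, $Q(x,2^{-j})$ is an \emph{obstacle of generation $j$}. We write $\cD$ for the union of the obstacles, and $\bar p=\sum_jp_j$.

Given an annulus and a set $U$, a square $Q$ is \emph{pivotal} if $U\cup Q$ crosses the annulus and $U\setminus Q$ does not. This depends only on $U\setminus Q$, and any square containing a pivotal square is pivotal.

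\begin{proposition}\label{prop_stab}
There is $\eps_0>0$, and for each $L_0\ge0$ a constant $C(L_0)$, with the following property. Let $0\le k\le J$ and let $V$ be a profile of depth $J$. Take an obstacle system with $\bar p\le\eps_0$, generations in $[k,J]$ and centres in $[-4,4]^2$. Fix $a\in\mathbb R$, an annulus $A^*=A(x^*,s^*)$ with $s^*\ge1$, a continuous function $g$ that is $L_0$-Lipschitz on $Q(0,10)$, and an open set $O$ disjoint from $Q(0,10)$. Put
\[
U_0=\{V[g]>a\}\cup O,\qquad U=U_0\cup\cD,
\]
and let $\PP^*$ be the conditional law given the noise outside $Q(0,10)\times(0,1]$.
\begin{enumerate}
\item[(a)] Let $P_{j,x}$ be the event that $Q(x,2^{-j})$ is pivotal for $A^*$ and $U$. Then $\sum_{x\in\LL_j}\PP^*(P_{j,x})\le C(L_0)$ for all $0\le j\le k$. The same holds for $U=U_0\cup(\cD\cap\{X_{2^{-k}}>a\})$.
\item[(b)] $\PP^*(U\text{ crosses }A^*)\le\PP^*(U_0\text{ crosses }A^*)+C(L_0)\,\bar p$.
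\end{enumerate}
\end{proposition}

With one exception, we use the case $A^*=A$, $g=0$, $O=\emptyset$. There the conditioning and the restriction on the centres play no role, and Lemma \ref{lem_tight} gives
\begin{equation}\label{eq_stab}
\PP\big(\{V>m(V)+L\}\cup\cD\text{ crosses }A\big)\le C/L+C_1\bar p\qquad(L>0),
\end{equation}
where $C_1$ is the constant in (b) for $L_0=0$.

\subsection{Proof of Proposition \ref{prop_stab} given Lemma \ref{lem_tight}}

We use induction on $J$, assuming \eqref{eq_stab} for smaller depths. The constants $C_1$ and $\eps_0$ are fixed at the end. Let $\cE$ be the event that $U$ crosses $A^*$, let $\Pi_j$ be the sum in (a), and put $\Pi_j^*=\max(1,\Pi_0,\dots,\Pi_{j-1})$.

\emph{Step 1: decoupling.} Let $0\le i\le j\le k$. For $x\in\LL_j$, let $N_x\in\cF_i(Q(x,10\cdot2^{-i})\cap Q(0,10))$ have probability at most $\eps$. We claim that
\begin{equation}\label{eq_dec}
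\sum_{x\in\LL_j}\PP^*(P_{j,x}\cap N_x)\le C4^{j-i}\eps\,\Pi_j^* .
\end{equation}
For $i<5$ this follows by counting the points $x$. Otherwise let $x'\in\LL_{i-5}$ be nearest to $x$. Its square contains $Q(x,16\cdot2^{-i})$, so $P_{j,x}\subset P_{i-5,x'}$. All obstacles have generation at least $i$, so the variables defining $N_x$ affect $U$ only inside $Q(x,16\cdot2^{-i})$. Hence $P_{i-5,x'}$ is independent of $N_x$, and \eqref{eq_dec} follows.

Call $x\in\LL_j$ \emph{$L$-steep} if $\sup_{Q(x,5\cdot2^{-i})}|\nabla\phi_i|>L2^{(i+j)/2}$ for some $0\le i<j$. If $x$ is not $L$-steep, then $|\nabla X^{0,j}|\le3L2^j$ on $Q(x,10\cdot2^{-j})$. By \eqref{eq_dec}, for $L\ge1$,
\begin{equation}\label{eq_steep}
\sum_{x\in\LL_j}\PP^*(P_{j,x},\ x\text{ is $L$-steep})\le C\sum_{i<j}4^{j-i}e^{-cL^22^{j-i}}\Pi_j^*\le\frac CL\Pi_j^* .
\end{equation}

\emph{Step 2: a bounded shift decides a typical pivotal square.} Since $\Pi_j\le C$ for $j<10$, let $10\le j\le k$. For $x\in\LL_j$ write $Q=Q(x,2^{-j})$ and $A_x=A(x,2^{-j})$. Put $m_j=\EE T^\times(V^j;x,2^{-j})$, $w_x=w_{j-1,Q(x,5\cdot2^{-j})}$ and $Z_x=\langle W,w_x\rangle$. Call $x$ \emph{good} if
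\begin{itemize}
\item $x$ is not $L$-steep and $|Z_x|\le L$;
\item $\{V^j>m_j-L\}$ contains a circuit of $A_x$, and $\{V^j>m_j+L\}\cup\cD$ does not cross $A_x$.
\end{itemize}
By scaling, Lemma \ref{lem_tight} and the induction hypothesis, the second condition fails with probability at most $C/L+C_1\bar p$. So \eqref{eq_dec} and \eqref{eq_steep} give
\begin{equation}\label{eq_bad}
\sum_x\PP^*(P_{j,x},\ x\text{ not good})\le C(1/L+C_1\bar p)\Pi_j^*.
\end{equation}

Suppose that $Q$ is pivotal. A crossing of $A^*$ in $U\cup Q$ visits $Q$, so $U$ crosses $A_x$. A circuit of $A_x$ in $U$ would allow this crossing to be diverted around $Q$, so there is none. Suppose also that $x$ is good, and put $b=a-g(x)-X^{0,j}(x)$. On $A_x$, the functions $V[g]-a$ and $V^j-b$ differ by at most $L'=C(L+L_0)$. The two observations just made force $|b-m_j|\le L+L'$.

Let $t=2(L+L')$. The shifts $W\pm tw_x$ change neither $V^j$ nor $\cD$, and they change $V[g]$ by $\pm t$ on $A_x$. The positive shift enlarges $U$ and creates a circuit of $A_x$, so that $\cE$ holds. The negative shift shrinks $U$ and destroys all crossings of $A_x$, so that $\cE$ fails.

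\emph{Step 3: summing over $x$.} Condition on all the randomness except the Gaussian coordinate $Z_x$. By monotonicity, $\cE$ is then of the form $\{Z_x>\theta\}$ with $\theta\in[-\infty,\infty]$. The conditional mean of $\one_\cE Z_x$ is a constant times the density of $Z_x$ at $\theta$. By Step 2, if $Q$ is pivotal and $x$ is good, then $|\theta|\le L+t\|w_x\|_2^2$. Therefore
\[
\PP^*(P_{j,x},\ x\text{ good})\le C(L,L_0)\,\EE^*[\one_\cE Z_x].
\]
Now $\sum_x\hat w_x\le C\hat w_*$, where $w_*=w_{0,Q(0,6)}$. The set $U$ depends on the layers $i<j$ only through their sum, and is increasing in it. Hence for every $t'>0$, the event $\cE$ is at most as likely after the shift $t'\sum_xw_x$ as after the shift $Ct'w_*$. Differentiating at $t'=0$ with \eqref{eq_CM} gives
\[
\sum_x\EE^*[\one_\cE Z_x]\le C\,\EE^*[\one_\cE\langle W,w_*\rangle]\le C .
\]
Together with \eqref{eq_bad}, this yields $\Pi_j\le C(L,L_0)+C(1/L+C_1\bar p)\Pi_j^*$. Fix $L$ with $C/L\le1/4$. If $CC_1\eps_0\le1/4$, then induction on $j$ proves (a), with a constant that does not depend on $C_1$.

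\emph{Step 4: proof of (b).} Insert the generations in the order $J,J-1,\dots,k$. To insert generation $j$, keep each of its obstacles independently with probability $q$, and let $q$ run from $0$ to $1$. By Russo's formula, the $q$-derivative of $\PP^*(\cE)$ is at most $\sum_x\PP^*(P_{j,x}\cap D_{j,x})$, computed for the intermediate system. That system has generations in $[j,J]$. By \eqref{eq_dec} and (a), the derivative is at most $C(L_0)p_j$. This proves (b) with a constant not depending on $C_1$. We let $C_1$ be its value for $L_0=0$, and then choose $\eps_0$. \qed

\subsection{Proof of Lemma \ref{lem_tight}}

We use three known results.
\begin{itemize}
\item \emph{RSW} \cite[Theorem 1]{KST}. For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. For any positively associated bond percolation that is invariant under the symmetries of $\Z^2$, if $[-\rho n,\rho n]\times[-n,n]$ is crossed the short way with probability $p$, then it is crossed the long way with probability at least $\psi_\rho(p)$.
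\item \emph{OSSS} (\cite{OSSS}; see \cite[Section 2.3]{DRT} for general product spaces). Suppose that a randomised algorithm determines an event $E$ by querying independent variables, and queries the $i$th with probability $\delta_i$. Then $\Var\one_E\le\sum_i\delta_i\,\PP(\text{resampling the $i$th variable changes }\one_E)$.
\item \emph{Pisier's inequality} \cite{Pis}. If $F$ is Lipschitz and $Z,Z'$ are independent standard Gaussian vectors, then $\EE|F(Z)-F(Z')|\le\sqrt{\pi/2}\,\EE|\nabla F(Z)|$.
\end{itemize}
In this proof, put $J=n$ for the first kind of profile and $J=\lfloor\log^2N\rfloor$ for the second. Then $\cR\subset[0,2^{-J}]$, and $\Var X^{J,n}_r(z)\le Ce^{\sqrt J}$ for $r\in\cR$. The main point is the bound
\begin{equation}\label{eq_window}
\EE\big(T^\times(V)-T^\circ(V)\big)_+\le C .
\end{equation}
Take a square lattice of very small dyadic mesh, and call an edge open if $V>a$ at its midpoint. The lattice versions of $T^\times$ and $T^\circ$ converge to the continuous ones as the mesh tends to $0$. By Fatou's lemma, it suffices to prove \eqref{eq_window} for them. By duality, an annulus has an open crossing but no open circuit exactly when it is crossed by an \emph{interface} between open and dual clusters. For $A$, this event is $\mathcal I_a=\{T^\circ\le a<T^\times\}$.

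\emph{Step 1: one annulus.} The configurations given by $V^i$ plus a constant are invariant. They are positively associated by Pitt's theorem \cite{Pitt}, since all covariances are non-negative. An annulus is a union of four rectangles of aspect ratio $6$. If these are crossed the short way with probability at least $1/2$, then there is an open circuit with probability at least $\psi_6(1/2)^4$. Otherwise, with probability at least $1/16$, there is no open crossing. In particular, $\PP(\mathcal I_a)\le1-c$.

\emph{Step 2: many annuli.} Fix a lattice point $x$. For $0\le i<J$ put $A_i=A(x,16\cdot2^{-i})$. The restriction of $V^i$ to $A_i$ depends on the noise in
\[
\{(y,t):\ t\le2^{-i},\ 14\le2^i\|y-x\|\le26\}.
\]
These regions are disjoint. Condition on the noise outside their union. This determines $X^{0,i}$ on $Q(x,25\cdot2^{-i})$ for every $i$, and makes the configurations in the $A_i$ independent.

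Suppose that $X^{0,i}$ takes values in $[b,b+L]$ on that square, and apply Step 1 to $V^i+b$. In the first alternative, $V\geq V^i+b$ has a circuit with probability at least $c$. In the second, we shift layer $i$ and use \eqref{eq_CM} to see that $V\le V^i+b+L$ has no crossing with probability at least $c(L)$. In both cases, an interface crosses $A_i$ with conditional probability at most $1-c(L)$.

The oscillation of $X^{0,i}$ on that square is at most $C\sum_{l<i}2^{l-i}G_l$, where the variables $G_l=2^{-l}\sup_{Q(x,25\cdot2^{-l})}|\nabla\phi_l|$ are i.i.d.\ with Gaussian tails. Summing over $M$ consecutive values of $i$ gives at most $C\sum_l\alpha_lG_l$, with $0\le\alpha_l\le1$ and $\sum_l\alpha_l\le M$. By the exponential Markov inequality, this is at most $C'M$ outside an event of probability $e^{-M}$. In that case, half of the oscillations are at most $2C'$. Thus, for $j\le J$ and $d\le1$, uniformly in $a$,
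\begin{equation}\label{eq_arm}
\PP\big(\text{an interface joins }Q(x,C2^{-j})\text{ to distance $d$ from }x\big)\le C(2^jd)^{-c}.
\end{equation}

\emph{Step 3: the algorithm.} Cut the noise into cells $S\times(2^{-j-1},2^{-j}]$ of level $j<J$ and cells $S\times(0,2^{-J}]$ of level $j=J$, where $S$ is a dyadic square of side $2^{-j}$. Choose uniformly a lattice contour $\partial Q(0,\rho)$ with $1<\rho<3/2$. Determine the edges touching it. Then follow each interface that meets these edges until it closes up or leaves $A$. To determine an edge, query all cells on which it depends. This algorithm decides $\mathcal I_a$. By \eqref{eq_arm}, averaged over $\rho$, it queries a given cell of level $j$ with probability at most $Ce^{-cj}$.

Apply OSSS and integrate over $a$. Resampling a cell changes $\one_{\mathcal I_a}$ for a set of $a$ whose length is at most the sum of the absolute changes of $T^\times$ and $T^\circ$. By Step 1 and Pisier's inequality,
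\[
\EE(T^\times-T^\circ)_+\le C\int\Var\one_{\mathcal I_a}\,da\le C\sum_{j\le J}e^{-cj}\sum_{\mathsf c\text{ of level }j}\EE\big[|\nabla_{\mathsf c}T^\times|+|\nabla_{\mathsf c}T^\circ|\big],
\]
where $\nabla_{\mathsf c}$ is the gradient with respect to the noise in the cell $\mathsf c$. Each threshold is built from finitely many variables $X^{0,n}_r(z)$ by taking maxima and minima. Almost surely, its gradient is therefore that of one of these variables. Such a variable involves a bounded number of cells of each level. So the inner sum is at most $C$ for $j<J$, and at most $Ce^{\sqrt J}$ for $j=J$. This proves \eqref{eq_window}.

\emph{Step 4: conclusion.} For neighbours $x,x'\in\Z^2$ we have $T^\circ(V;x,1)\le T^\times(V;x',1)$. With \eqref{eq_window}, this shows that the four thresholds at $x$ and $x'$ are within $C$ of each other in $L^1$. Hence so are $T^\times(V;0,1)$ and $T^\times(V;8,1)$, which are independent and have the same law. The first claim follows. If $\cR$ has one element, then $-V$ has the law of $V$. So $\EE T^\circ(V)=-m(V)$ by duality, and $|m(V)|\le C$. \qed

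\section{The almost sure total disconnectedness above the threshold}\label{sec_up}

Theorem \ref{th_main}(i) will follow from the next two statements. The first is a two-sided version of \eqref{eq_stab}.

\begin{proposition}\label{prop_two}
Let $J\le n<\infty$ and $a>0$. For every obstacle system with generations in $[0,J]$,
\[
\PP\big(\{|X^{0,n}|>a\}\cup\cD\text{ crosses }A\big)\le C(\bar p+1/a).
\]
\end{proposition}

\begin{lemma}\label{lem_obs}
There are a summable sequence $(p_j)$ and a function $b(r)\sim\sigma\sqrt{2\log\log1/r}$, $r\to0$, with the following property. For all large $j_1$ and all $J\ge j_1$, there is an obstacle system with generations $j\in[j_1,J]$ and densities $p_j$ such that every continuum $\gamma\subset A\setminus\cD$ of diameter at least $1$ satisfies
\[
|X_r(z)|\le\max_\gamma|X^{0,2J}|+b(r)+M_{j_1}\qquad(z\in\gamma,\ 2^{-J}\le r\le4^{-j_1}).
\]
Here $M_{j_1}=2\sup_{Q(0,2)}|X^{0,j_1}|$.
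\end{lemma}

\begin{proof}[Proof of Theorem \ref{th_main}(i) given Proposition \ref{prop_two} and Lemma \ref{lem_obs}]
Given $\eps>0$, choose $a$ and $j_1$ so that $C(\sum_{j\ge j_1}p_j+1/a)\le\eps$. For each $J$, with probability at least $1-\eps$, the compact set $A\cap\{|X^{0,2J}|\le a\}\setminus\cD$ separates $0$ from $\infty$. Then so does one of its components, which has diameter at least $1$. By Lemma \ref{lem_obs}, the compact set
\[
F_J=\{z\in A:\ |X_r(z)|\le a+b(r)+M_{j_1}\text{ for }2^{-J}\le r\le4^{-j_1}\}
\]
then separates $0$ from $\infty$. These sets decrease in $J$, and a path that meets all of them meets their intersection. So $\bigcap_JF_J$ separates $0$ from $\infty$ with probability at least $1-\eps$.

Let $\eps\to0$, and use scaling and \eqref{eq_couple}. Almost surely, every annulus $A(x,2^{-j})\subset\D$ with $x\in\Z_j$ contains a compact set $F$ that separates $x$ from $\infty$ and satisfies
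\begin{equation}\label{eq_upper}
\limsup_{r\to0}\ \max_{z\in F}\frac{|h_r(z)|}{\sqrt{\log\log1/r}}\le c_*.
\end{equation}
The component of $\C\setminus F$ containing $Q(x,2^{-j})$ has its boundary in $F$. These components are the required neighbourhoods.
\end{proof}

\subsection{Proof of Proposition \ref{prop_two}}\label{sec_two}

The difficulty is that a path can pass from $\{X^{0,n}>a\}$ to $\{X^{0,n}<-a\}$ through an obstacle. We enlarge the obstacles until one sign suffices. We may assume that $\bar p$ is small and $a$ is large.

Write $s_j=2^{-j}$ and let $L$ be a large constant. For multiples $j$ of $8$ in $[0,J]$, we define events $E_{j,x}$, $x\in\Z_j$, by downward recursion. When $E_{j,x}$ occurs, call $Q(x,s_j)$ a \emph{core} and $Q(x,32s_j)$ a \emph{halo} of generation $j$. Let $\mathcal H_j$ be the union of the halos of generations greater than $j$. Call $(j,x)$ \emph{tame} if
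\begin{itemize}
\item no $E_{j,x'}$ with $10s_j\le\|x'-x\|\le100s_j$ occurs, and
\item neither $\{X^{j,n}>L\}\cup\mathcal H_j$ nor $\{X^{j,n}<-L\}\cup\mathcal H_j$ crosses $A(x,16s_j)$.
\end{itemize}
The event $E_{j,x}$ occurs if, for some $y$ with $\|y-x\|\le s_j/2$, one of the following holds:
\begin{enumerate}
\item[(1)] $D_{i,y}$ occurs for some $j\le i<j+8$;
\item[(2)] $E_{j+8,y}$ occurs and $(j+8,y)$ is not tame;
\item[(3)] for some $i>j$, $E_{i,y}$ occurs and $\sup_{Q(x,s_j)}|\nabla X^{j,j+8}|>L2^{(i+j)/2}$.
\end{enumerate}
Every obstacle lies in a core, and by induction $E_{j,x}\in\cF_j(Q(x,4s_j))$.

\emph{Step 1: cores are sparse.} Let $q_j=\sup_x\PP(E_{j,x})$ and $\Sigma_j=\sum_{i\ge j}q_i$. The halos of generation $i\ge8$ are covered by an obstacle system of generation $i-6$ and density $Cq_i$. A crossing of $A(y,16s_i)$ crosses one of a bounded number of annuli $A(y',s_i)$. So, by \eqref{eq_stab}, $(i,y)$ fails to be tame with probability at most $C(\Sigma_i+1/L)$, provided that $\Sigma_i$ is small.

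Tameness of $(i,y)$ involves only variables located outside $Q(y,6s_i)$, so it is independent of $E_{i,y}$. The two events in (3) involve different layers. Hence
\[
q_j\le C\sum_{j\le i<j+8}p_i+C(\Sigma_{j+8}+1/L)\,q_{j+8}+C\sum_{i>j}4^{i-j}e^{-cL^22^{i-j}}q_i .
\]
Summing gives $\Sigma_j\le C\bar p+C(\Sigma_{j+8}+1/L)\Sigma_{j+8}$. Fix $L$ large. For small $\bar p$, downward induction gives $\Sigma_0\le2C\bar p$.

\emph{Step 2: paths keep their sign.} Let $a\ge4L$ and $U_j^\pm=\{\pm X^{0,n}>a\}\cup\mathcal H_j$. We show by downward induction that
\begin{quote}
every path $\pi$ in $\{|X^{0,n}|>a\}\cup\cD$ that meets no core of generation at most $j$ lies entirely in $U_j^+$ or entirely in $U_j^-$.
\end{quote}
For the largest $j$, the path avoids $\cD$, and the claim holds by continuity. Assume the claim for $i=j+8$. Let $Y$ be the set of centres of the cores of generation $i$ met by $\pi$.

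For $y\in Y$, conditions (2) and (3) have not produced a larger core containing the core at $y$. So $(i,y)$ is tame, and $|\nabla X^{0,i}|\le L2^i/15$ on $Q(y,32s_i)$. Thus $|X^{0,i}-X^{0,i}(y)|\le3L$ on $A(y,16s_i)$. If $X^{0,i}(y)\ge0$, tameness shows that $U_i^-$ does not cross this annulus. Otherwise $U_i^+$ does not.

Let $Y'$ be a maximal subset of $Y$ with mutual distances at least $10s_i$. By tameness, the halos of $Y'$ are disjoint. The squares $Q(y,16s_i)$, $y\in Y'$, cover the cores centred in $Y$. Consider the maximal sub-paths of $\pi$ that avoid these squares, and keep those that are not contained in a halo of $Y'$. There are finitely many of them, and the rest of $\pi$ lies in the halos. By the induction hypothesis, each lies in $U_i^+$ or in $U_i^-$. Two consecutive ones cross the same annulus $A(y,16s_i)$, so they have the same sign. This proves the claim for $j$.

A core of generation $0$ meets $A$ with probability at most $C\bar p$. If none does, a crossing as in the proposition lies in $U_0^+$ or in $U_0^-$. We conclude by \eqref{eq_stab} and Step 1. \qed

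\subsection{An extremal problem}

The constant $\sigma$ enters both halves of the proof through the next lemma. Let
\[
\omega(d\rho)=\frac1{\pi^2\rho}\log\Big|\frac{1+\sqrt\rho}{1-\sqrt\rho}\Big|\,d\rho,\qquad\rho\in(0,\infty).
\]
In the variable $t=\log\rho$, its density is $\frac2{\pi^2}\sum_{n\text{ odd}}n^{-1}e^{-n|t|/2}$. So $\omega$ is a probability measure. It gives mass at most $C\sqrt\delta$ to any interval of length $\delta$, and at most $C/\sqrt R$ to $(R,\infty)$.

\begin{lemma}\label{lem_ext}
\begin{enumerate}
\item[(a)] For $F\in C_c^\infty(\C)$, $z\in\C$ and $r>0$,
\[
F_r(z)-\int\Big(\min_{\partial B(z,\rho r)}F\Big)\,\omega(d\rho)\le\sigma\|F\|_\nabla .
\]
\item[(b)] For each $\eta>0$ there is a non-negative $f\in C_c^\infty(\C\setminus[0,\infty))$ with $f_1(0)>1$ and $\|f\|_\nabla\le(1+\eta)/\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\in\mathbb R$ and $0\le\theta\le2\pi$, set
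\[
\psi(e^{t+i\theta})=\frac4\pi\sum_{n\text{ odd}}n^{-2}e^{-n|t|/2}\sin(n\theta/2).
\]
This function is continuous, vanishes on $[0,\infty)$ and at infinity, and is harmonic off $[0,\infty)\cup\partial\D$. Across $\partial\D$, the derivative $\partial_t\psi$ jumps by $-\frac4\pi\sum_{n\text{ odd}}n^{-1}\sin(n\theta/2)=-1$. In particular, $\psi\ge0$ by the maximum principle. On the half-line, the two normal derivatives add up to $2\pi$ times the density of $\omega$. Green's formula gives
\[
(F,\psi)_\nabla=F_1(0)-\int F(\rho)\,\omega(d\rho)
\]
for every compactly supported Lipschitz $F$. Termwise integration gives $\|\psi\|_\nabla^2=\psi_1(0)=\frac8{\pi^2}\sum_{n\text{ odd}}n^{-3}=\sigma^2$.

For (a), we may take $z=0$ and $r=1$. Let $F^*$ be the circular symmetrisation of $F$. On each circle about $0$, it is the symmetric monotone rearrangement of $F$ whose minimum lies on the positive axis. It is Lipschitz, and $\|F^*\|_\nabla\le\|F\|_\nabla$ by the P\'olya--Szeg\H{o} inequality \cite[Chapter 7]{Bae}. The left side of (a) equals $(F^*,\psi)_\nabla$, so (a) follows from Cauchy--Schwarz. For (b), mollify $(\psi-\eps)_+$ with $\eps$ small, and multiply by a number slightly larger than $\sigma^{-2}$.
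\end{proof}

\subsection{Proof of Lemma \ref{lem_obs}}

\emph{Step 1: a tail bound.} We first show that, uniformly in $n$,
\begin{equation}\label{eq_tail}
\PP(T^\circ(X^{0,n})<-t)\le Ce^{-ct}.
\end{equation}
Let $t$ be large and put $l=\min(n,\lfloor ct\rfloor)$ with $c$ small. Then $\sup_A|X^{0,l}|\le t/2$ outside an event of probability $Ce^{-ct}$. This suffices if $l=n$. Otherwise, consider the sites $y\in\Z_l$ with $T^\circ(X^{l,n};y,2^{-l})>-t/2$. By Lemma \ref{lem_tight}, they form a percolation of density at least $1-C/t$, with bounded range of dependence. By Peierls' argument, outside an event of probability $Ce^{-c2^l}$ they contain a cycle around the hole in the middle third of $A$. Gluing the small circuits along this cycle proves \eqref{eq_tail}.

\emph{Step 2: the obstacles.} Let $n=2J$, $j\in[j_1,J]$ and $x\in\Z_j$. Put
\[
\nu=\lceil(\log j)^{1/4}\rceil,\qquad\lambda=(\log j)^{3/8},\qquad j'=j+3\nu,\qquad I_j=[2^{-j-2\nu-3},2^{-j-2\nu}].
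\]
Note that $\nu=o(\lambda)$, and that $2^\nu$ grows faster than any power of $\log j$. The intervals $I_j$ cover $[2^{-J},4^{-j_1}]$. For $j\le l\le j'$ and $y\in\Z_l\cap\overline{Q(x,2^{-j})}$, define
\[
G_{l,y}=2^{-l}\sup_{Q(y,2\cdot2^{-l})}|\nabla\phi_l|\quad(l<j'),\qquad G_{j',y}=\max_\pm\big(-T^\circ(\pm X^{j',n};y,2^{-j'})\big)_+ .
\]
Let $\omega_\nu$ be $\omega$ conditioned on $(0,2^\nu]$, and set
\[
\mathcal L_{z,r}(F)=F_r(z)-\int\Big(\min_{\partial B(z,\rho r)}F\Big)\omega_\nu(d\rho),\qquad
\mathcal Z^\pm=\sup_{\|z-x\|\le2^{-j-1},\ r\in I_j}\big[\mathcal L_{z,r}(\pm X^{j,j'})\pm X^{j'}_r(z)\big].
\]
Let $D_{j,x}$ be the event that at least one of the following holds:
\begin{enumerate}
\item[(1)] some $G_{l,y}$ exceeds $\log^2j$, or for some $l$ more than $\log^2j$ of them exceed $\lambda$;
\item[(2)] $\max(\mathcal Z^+,\mathcal Z^-)>\sigma\sqrt{2\log j}+\lambda$.
\end{enumerate}
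This event belongs to $\cF_j(Q(x,4\cdot2^{-j}))$.

\emph{Step 3: their density.} There are at most $C64^\nu$ variables $G_{l,y}$, and they have uniformly exponential tails by \eqref{eq_tail}. So the expected number exceeding $\lambda$ is at most $1/e$. For each $l$, they split into a bounded number of families of independent variables. Hence (1) has probability at most $Ce^{-c\log^2j}$.

The functional $\mathcal L_{z,r}$ is subadditive. By Lemma \ref{lem_ext}(a), $\mathcal L_{z,r}(F)\le\sigma\|F\|_\nabla+C2^{-\nu/2}\sup|F|$ for $F\in C_c^\infty(\C)$. A shift $w$ of the noise near $x$ adds to $X^{j,j'}$ a function $F$ with $\|F\|_\nabla\le\|w\|_2$ and $\sup|F|\le\sqrt{3\nu}\|w\|_2$. It changes $X^{j'}_r(z)$ by at most $C2^{-\nu/2}\|w\|_2$. So $\mathcal Z^\pm$ is a Lipschitz function of the noise, with constant
\[
\sigma+C\sqrt\nu\,2^{-\nu/2}=\sigma+o(1/\log j).
\]
Also $\EE\mathcal Z^\pm\le C\nu$, by Dudley's bound. By Gaussian concentration, (2) has probability at most $2j^{-1}\exp(-c(\log j)^{7/8})$. Both bounds are summable in $j$ and do not depend on $J$.

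\emph{Step 4: circle averages on $\gamma$.} Let $a=\max_\gamma|X^{0,n}|$, $z\in\gamma$ and $r\in I_j$. Write $y_l(v)$ for a point of $\Z_l$ nearest to $v$, and take $x=y_j(z)$. Since $z\notin\cD$, the event $D_{j,x}$ fails.

For each $\rho\le2^\nu$, pick $v\in\gamma\cap\partial B(z,\rho r)$. The continuum $\gamma$ meets every circuit of $A(y_{j'}(v),2^{-j'})$. So there is $v'\in\gamma$ with $\|v'-v\|\le2\cdot2^{-j'}$ and $X^{j',n}(v')\ge-G_{j',y_{j'}(v)}-1$. As $X^{0,n}(v')\le a$, we get
\[
\min_{\partial B(z,\rho r)}X^{j,j'}\le X^{j,j'}(v)\le a+1-X^{0,j}(v')+\Theta,\qquad\Theta=3\sum_{l=j}^{j'}2^{l-j'}G_{l,y_l(v)}.
\]
We always have $\Theta\le6\log^2j$, and the terms with $l<j'-\nu/2$ contribute at most $1$. So $\Theta\le6\lambda+1$ unless $G_{l,y_l(v)}>\lambda$ for some $l\ge j'-\nu/2$. Since (1) fails, this confines $\rho$ to at most $\nu\log^2j$ intervals of length $C2^{-\nu/2}$. Their total $\omega_\nu$-mass is $o(1/\log^2j)$.

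Next, $z$ lies in no obstacle of generation $i\in[j_1,j)$, so $|\nabla\phi_i|\le2^i\log^2i$ on $Q(z,2^{-i})$. Therefore $|X^{0,j}_r(z)-X^{0,j}(v')|\le M_{j_1}+1$. Integrating over $\rho$, we obtain
\[
X_r(z)\le\mathcal Z^++a+M_{j_1}+6\lambda+4\le a+M_{j_1}+\sigma\sqrt{2\log j}+7\lambda+4 .
\]
The same argument applies to $-X$. Since $\log j\sim\log\log1/r$ for $r\in I_j$, the lemma follows. \qed

\section{The almost sure connectedness at the threshold and its consequences}\label{sec_low}

For large $N$, write $V_\cR=\max_{r\in\cR}X_r$ and put
\[
H=\lceil\log^2N\rceil,\qquad \cR_N=\{2^{-i}:H\le i\le N\},\qquad K=K_N=\max(0,m(V_{\cR_N})).
\]
Note that $m(V_\cR)$ is increasing in $\cR$. The key estimate bounds from below the effect of one more radius.

\begin{proposition}\label{prop_gain}
For each $\eta>0$ there is $c_\eta>0$ such that the following holds for all large $N$. If $r=2^{-\ell}\in\cR_N$ and $\emptyset\neq\cR\subset\cR_N\cap(0,2^{-2H}r]$, then
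\[
m(V_{\cR\cup\{r\}})-m(V_\cR)\ge c_\eta\exp\Big(-\frac{(1+3\eta)^2K^2}{2\sigma^2}\Big).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{th_main}(ii) and Corollary \ref{cor_height} given Proposition \ref{prop_gain}}

Start from $\cR=\{2^{-N}\}$, for which $m(V_\cR)\ge-C$ by Lemma \ref{lem_tight}. Add the radii $2^{-N+2H},2^{-N+4H},\dots$ one at a time. This gives
\[
K+C\ge\frac{c_\eta N}{3H}\exp\Big(-\frac{(1+3\eta)^2K^2}{2\sigma^2}\Big).
\]
As $\eta$ is arbitrary, $\liminf_N K_N/\sqrt{\log N}\ge\sqrt2\sigma$. Fix $0<c<\sqrt2\sigma$, $j\ge0$ and $x\in\Z_j$. By Lemma \ref{lem_tight}, scaling and the continuity of $X^{0,j}$,
\begin{equation}\label{eq_lower}
\PP\Big(\max_{r\in2^{-j}\cR_N}X_r>c\sqrt{\log N}\text{ on some circuit of }A(x,2^{-j})\Big)\longrightarrow1\qquad(N\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th_main}(ii)]
For rational $c'\in(0,\sqrt2\sigma)$ and integers $l\ge2$, consider the closed sets
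\[
F^\pm_{c',l}=\{z:\ \pm X_r(z)\le c'\sqrt{\log\log1/r}\text{ for all }r\le2^{-l}\}.
\]
Every continuum meets all circuits of some annulus $A(x,2^{-j})$. By \eqref{eq_lower} with $c>c'$, and by symmetry, almost surely none of these sets contains a continuum.

Let $\gamma\subset\D$ be a continuum. Every non-empty relatively open subset of $\gamma$ contains a continuum. So each $F^\pm_{c',l}\cap\gamma$ is nowhere dense in $\gamma$. By Baire's theorem, some $z\in\gamma$ lies in none of these sets. By \eqref{eq_couple}, $\Lambda^+(z)\ge c_*$ and $\Lambda^-(z)\ge c_*$.

Finally, let $S\subset\D$ meet every continuum in $\D$. If $S$ were disconnected, it would be covered by two disjoint open subsets of $\D$, both meeting $S$. The rest of $\D$ would be a relatively closed set that separates $\D$ and avoids $S$. Such a set cannot have topological dimension zero \cite[Chapter IV]{HW}. Being locally compact, it then contains a continuum, which is a contradiction.
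\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_height}]
For the upper bound, take a separating component of the set $F\subset A(0,1/8)$ in \eqref{eq_upper}. For the lower bound, note that each admissible continuum meets all circuits of one of finitely many annuli $A(x,2^{-5})$. Apply \eqref{eq_lower} with $N=\lfloor\log_21/\eps\rfloor-5$, and then \eqref{eq_couple}.
\end{proof}

\subsection{Proof of Proposition \ref{prop_gain}}

Write $V=V_\cR$, which is a profile of depth $\ell+H$. Mark each site $y\in\LL_\ell$ independently with probability $q\le\eps_0$, and put
\[
U=\{V>a\}\cup\bigcup_{y\text{ marked}}\big(Q(y,r)\cap\{X_r>a\}\big).
\]
Let $\cE$ be the event that $U$ crosses $A$. Then $\cE=\{T_q>a\}$ for a threshold $T_q$ with $T^\times(V)\le T_q\le T^\times(V_{\cR\cup\{r\}})$. Let $\mathcal P_y$ be the event that $\cE$ fails but would hold if $y$ were marked. By Russo's formula,
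\begin{equation}\label{eq_russo}
\frac d{dq}\EE T_q\ge\sum_{y\in\LL_\ell}\int\PP(\mathcal P_y)\,da .
\end{equation}
We bound the right side from below for all $q\le q_0$, where $q_0$ depends only on $\eta$. We may assume that $m(V_{\cR\cup\{r\}})-m(V)\le1$. By Lemma \ref{lem_tight}, there is then an interval $I$ of bounded length with $\PP(T_q\in I)\ge1/2$.

The plan is to start from a pivotal square of size $s=2^{-k}$, where $s/r\ge8$ is a constant fixed in Section \ref{sec_pat}. We join its two arms by a wall that has one small door, placed at the tip of a slit. We then close the door with a large circle average. All parameters depend only on $\eta$, and $N$ is taken large last. In particular, $k\ge10$.

\subsubsection{There are enough pivotal squares}

For $x\in\LL_k$, let $P_x$ be the event that $Q(x,s)$ is pivotal for $A$ and $U$. For events $B_x$, which may depend on $a$, write
\[
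\mu(B_x)=\int_I\sum_{x\in\LL_k}\PP(B_x)\,da.
\]
Proposition \ref{prop_stab}(a) gives $\mu(P_x)\le C$. It also allows us to use \eqref{eq_dec} and \eqref{eq_steep} with $\Pi_k^*\le C$.

Let $Z_x=\langle W,w_{k+2,Q(x,s/2)}\rangle$. The sum of these shifts adds $1$ to $X$ on $[-4,4]^2$, and so adds $1$ to $T_q$. By \eqref{eq_CM}, the density of $T_q$ at $a$ is $\sum_x\EE[\one_\cE Z_x]$. The variable $Z_x$ is centred and independent of $U\setminus Q(x,s)$. Therefore
\[
\EE[\one_\cE Z_x]=-\EE[\one_{P_x\setminus\cE}Z_x]\le C\,\PP(P_x)^{1/2}\,\PP(P_x\setminus\cE)^{1/2}.
\]
Sum over $x$, integrate over $I$ and apply Cauchy--Schwarz. This gives an absolute constant $c_0>0$ such that
\begin{equation}\label{eq_many}
\mu(P_x\setminus\cE)\ge5c_0 .
\end{equation}

\subsubsection{Few pairs of small squares complete a crossing}

Let $d=\delta s\ge r$ be dyadic. Call a pair $y_1,y_2\in d\Z^2\cap\overline{Q(x,4s)}$ \emph{fatal} if $U\cup Q(y_1,d)\cup Q(y_2,d)$ crosses $A$; we allow $y_1=y_2$. For $L\ge1$ and an integer $M\ge1/\eps_0$, consider the conditions
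\begin{enumerate}
\item[(R1)] $x$ is not $L$-steep;
\item[(R2)] no site of $Q(x,20s)$ is marked;
\item[(R3)] there do not exist $M^2$ pairwise disjoint fatal pairs.
\end{enumerate}
By \eqref{eq_steep}, we can fix $L$ so that $\mu(P_x,\text{ (R1) fails})\le c_0$.

Next, add each square $Q(y,d)$, $y\in d\Z^2\cap\overline{Q(x,4s)}$, to $U$ independently with probability $1/M$. If (R3) fails, the enlarged set crosses $A$ with probability at least $1-(1-M^{-2})^{M^2}\ge1/2$.

Condition on the marks and on the noise outside $Q(x,10s)\times(0,s]$. This determines (R1), (R2) and whether $Q(x,16s)$ is pivotal. When (R1) and (R2) hold, we apply Proposition \ref{prop_stab}(b) after mapping $Q(x,s)$ to $Q(0,1)$. The profile comes from $V^k$, the function $g$ from $X^{0,k}$, and the set $O$ from the marked sites. The obstacles are the added squares. So the conditional probability that both $\cE$ and (R3) fail is at most $2C(3L)/M$. The expected number of pivotal squares $Q(x,16s)$ is bounded by Proposition \ref{prop_stab}(a). Hence
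\[
\mu\big(P_x\setminus\cE,\text{ (R1) and (R2) hold, (R3) fails}\big)\le C\cdot C(3L)/M,
\]
whatever the value of $\delta$. Fix $M$ so that this is at most $c_0$. Then fix $\delta\le1/(4M^2)$, and put $\tau=d/128$.

\subsubsection{The patterns}\label{sec_pat}

Take $f$ from Lemma \ref{lem_ext}(b). Choose $R\ge1$ and $\theta\in(0,1)$ such that $\supp f\subset B(0,R)$ and $f_1>1$ on $Q(0,\theta)$. Fix the dyadic ratio $s/r$ so that $Rr\le\tau/8$.

A \emph{contour} is a curve $\partial Q(x,\rho)$ with $\rho\in4d\Z\cap[2s,3s]$. There are at least $M^2$ contours. A \emph{pattern} is an oriented arc $\alpha$ of a contour whose endpoints $z_1,z_2$ lie in $\tau\Z^2$ and satisfy $\|z_1-z_2\|\ge126\tau$. The number of patterns at $x$ depends only on $\eta$. For each pattern we make the following choices, in a way that commutes with translation and scaling.

Pick $z_0\in\alpha\cap\tau\Z^2$ that is not a corner and is at distance at least $40\tau$ from $z_1$ and $z_2$. Let $f_*$ be the image of $f$ under the similarity of ratio $r$ that sends $0$ to $z_0$ and the positive axis to the direction of $\alpha$ towards $z_1$. Removing $Q(z_0,\theta r/2)$ from $\alpha$ leaves two arcs $\alpha_1\ni z_1$ and $\alpha_2\ni z_2$. Put
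\[
S_1=\overline{Q(z_1,10\tau)}\cup\alpha_1,\qquad S_2=\overline{Q(z_2,10\tau)}\cup\alpha_2\cup\supp f_*,\qquad B_i=\overline{Q(z_i,20\tau)} .
\]
Since $\supp f$ avoids $[0,\infty)$, the compact sets $S_1\cup B_1$ and $S_2\cup B_2$ are disjoint. Fix a dyadic ratio $\xi/r$ such that, for every pattern, $200\xi$ is less than their distance and less than $\theta r$. Let $\varrho=\dist(\cdot,S_1\cup S_2)$. Choose a smooth $\Psi:\C\to[-1,1]$ such that
\begin{itemize}
\item $\Psi=1$ on $\{\varrho\le10\xi\}$, $\Psi\le0$ on $\{\varrho\ge20\xi\}$, and $\Psi=0$ on $\{\varrho\ge70\xi\}$;
\item $\Psi=-1$ on $\{30\xi\le\varrho\le60\xi\}\setminus(Q(z_1,19\tau)\cup Q(z_2,19\tau))$;
\item $\Psi\ge0$ at distance at least $\tau/2$ from $\alpha$.
\end{itemize}
These requirements are compatible, because outside the two squares $Q(z_i,19\tau)$ the set $\{\varrho\le70\xi\}$ lies within $\tau/4$ of $\alpha$.

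We will shift $X$ by a combination of $\Psi$ and $f_*$, so we need the Cameron--Martin norm $\|\cdot\|_X$ of $X$. Write $\tilde\kappa$ for the radial Fourier transform of $\kappa$. The spectral density of $X$ is
\[
\mathsf S(p)=|p|^{-2}\int_0^{|p|}u\,\tilde\kappa(u)^2\,du,\qquad\text{where}\quad\int_0^\infty u\,\tilde\kappa(u)^2\,du=2\pi.
\]
So $\mathsf S$ is positive and bounded, and $1/\mathsf S(p)-|p|^2/2\pi$ is bounded. Hence, for $\Phi\in C_c^\infty(\C)$,
\begin{equation}\label{eq_norm}
\|\Phi\|_X^2\le\|\Phi\|_\nabla^2+C\|\Phi\|_2^2,\qquad\Var\big((X,\Phi)_X-(X,\Phi)_\nabla\big)\le C\|\Phi\|_2^2 .
\end{equation}
For $\Phi=\Psi$ or $\Phi=f_*$, the error terms are $O(s^2)$.

Let $m'=m(V_{\cR/\xi})$. For large $N$ we have $\cR/\xi\subset\cR_N$, and so $m'\le K$. Our last condition involves a constant $L_1$.
\begin{enumerate}
\item[(R4)] For all $y\in\xi\Z^2\cap Q(x,5s)$, both $T^\times(V;y,\xi)$ and $T^\circ(V;y,\xi)$ are within $L_1$ of $X^{0,k}(x)+m'$. On $Q(x,5s)$, $X_r$ is within $L_1$ of $X^{0,k}(x)$. For all patterns, $|(X,\Psi)_X|\le L_1$ and $|(X,f_*)_X|\le L_1$.
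\end{enumerate}
We can fix $L_1$ so that $\mu(P_x,\text{ (R1) holds, (R4) fails})\le c_0$. To see this, write $X=X^{0,k}+X^k$. Under (R1), the function $X^{0,k}-X^{0,k}(x)$ contributes a bounded amount to the thresholds, to $X_r$ and to the products $(X,\cdot)_\nabla$. The contributions of $X^k$, with the thresholds centred by $m'$, are controlled by a bounded number of $\cF_k(Q(x,10s))$-measurable variables. These are tight by scaling and Lemma \ref{lem_tight}, so \eqref{eq_dec} applies to them. Finally, the Gaussian error in \eqref{eq_norm} exceeds $1$ with probability at most $2e^{-c(\eta)/s^2}$, which is negligible even after summing over $x$.

By \eqref{eq_dec} with $i=k-2$, we have $\mu(P_x,\text{ (R2) fails})\le Cq(s/r)^2$. This is at most $c_0$ when $q\le q_0$, for a suitable $q_0$. Let $\mathcal G_x$ be the event that $P_x\setminus\cE$ and (R1)--(R4) all hold. By \eqref{eq_many},
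\begin{equation}\label{eq_good}
\mu(\mathcal G_x)\ge c_0 .
\end{equation}

\subsubsection{The surgery}

\begin{lemma}\label{lem_surgery}
On $\mathcal G_x$ there is a pattern such that the field $X+\Phi$, with the same marks, satisfies $\mathcal P_{z_0}$. Here
\[
\Phi=3L_1\Psi+(K+6L_1)f_*.
\]
\end{lemma}

\begin{proof}
\emph{The local level.} By (R2), $U=\{V>a\}$ in $Q(x,10s)$. Since $Q(x,s)$ is pivotal, $U$ crosses $A(x,s)$ and contains no circuit of it. So among the annuli $A(y,\xi)$ in (R4), at least one is crossed by $U$, and at least one has no circuit in $U$. Hence $|a-X^{0,k}(x)-m'|\le L_1$. It follows that, in $Q(x,5s)$,
\begin{equation}\label{eq_level}
T^\circ(V;y,\xi)\ge a-2L_1,\qquad T^\times(V;y,\xi)\le a+2L_1,\qquad X_r\ge a-K-2L_1 .
\end{equation}

\emph{Choice of the pattern.} Take a path in $U\cup Q(x,s)$ from $\overline{Q(0,1)}$ to $\C\setminus Q(0,3/2)$. Let $\Gamma_1$ be the union of $\overline{Q(0,1)}$ and the path up to its first visit to $\overline{Q(x,s)}$. Let $\Gamma_2$ be the union of $\C\setminus Q(0,3/2)$ and the path from its last visit onwards. Both sets are closed and connected, and they meet every contour.

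On each contour, take a shortest arc from a point $z_1$ with $\dist(z_1,\Gamma_1)\le\tau$ to a point $z_2$ with $\dist(z_2,\Gamma_2)\le\tau$. Let $y_i\in d\Z^2$ be a nearest point to $z_i$ on that contour. By (R3), the pair $y_1,y_2$ is not fatal for some contour, which we now fix. The square $Q(y_i,d)\supset Q(z_i,64\tau)$ meets $\Gamma_i$. So the two squares are disjoint, and $\|z_1-z_2\|\ge128\tau$. By minimality, the arc stays at distance at least $\tau$ from $\Gamma_1\cup\Gamma_2$. Shortening it by at most $\tau$ at each end, we obtain a pattern $\alpha$ such that
\begin{equation}\label{eq_pattern}
\dist(\alpha,\Gamma_1\cup\Gamma_2)\ge\tau,\qquad\dist(z_i,\Gamma_i)\le2\tau,\qquad U\cup B_1\cup B_2\text{ does not cross }A .
\end{equation}
Let $U'$ be the set defined like $U$ from the field $X+\Phi$. All radii in $\cR$ are at most $\xi$. So $U'\subset U\cup\{\varrho\le21\xi\}$, and $U'\supset U\cap(\Gamma_1\cup\Gamma_2)$.

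\emph{$U'$ does not cross $A$.} Suppose that a path $\pi$ in $U'$ does. It visits no point $z\notin B_1\cup B_2$ with $\varrho(z)=45\xi$. Indeed, it would then cross an annulus $A(y,\xi)$ on which $V$ has been lowered by $3L_1$, contrary to \eqref{eq_level}. Moreover, the endpoints of $\pi$ lie in $\Gamma_1\cup\Gamma_2$, so by \eqref{eq_pattern} they are not in $\{\varrho\le45\xi\}\setminus(B_1\cup B_2)$.

Consider a visit of $\pi$ to a point outside $B_i$ and within $21\xi$ of $S_i$. By the previous paragraph, it belongs to a sub-path that starts and ends in $B_i$ and stays within $45\xi$ of $S_i$. This sub-path avoids $B_{3-i}$. Replace the part of $\pi$ between its first and last visits to $B_1$ by a segment, and then do the same for $B_2$. All such visits disappear. The new path lies in $U\cup B_1\cup B_2$, contradicting \eqref{eq_pattern}.

\emph{Marking $z_0$ creates a crossing.} On $Q(z_0,\theta r)$, by \eqref{eq_level},
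\[
(X+\Phi)_r\ge(a-K-2L_1)-3L_1+(K+6L_1)>a .
\]
So marking $z_0$ adds this square to $U'$. For $i=1,2$, there is a curve in $S_i$ from a point of $\Gamma_i$ to $\partial Q(z_0,\theta r/2)$. Follow it, within distance $\xi$, by a nearest-neighbour path of $\xi\Z^2$. On the annuli $A(y,\xi)$ along this path, $V$ has been raised by at least $3L_1$. By \eqref{eq_level}, each of them has a circuit in $U'$. Consecutive circuits meet, the first meets $\Gamma_i$, and the last lies in $Q(z_0,\theta r)$. Hence $U'\cup Q(z_0,\theta r)$ crosses $A$.
\end{proof}

We can now conclude; in this last computation, constants depend on $\eta$. By (R4), $|(X,\Phi)_X|\le C(K+1)$ on $\mathcal G_x$. The Dirichlet norm is invariant under similarities, so \eqref{eq_norm} gives $\|\Phi\|_X\le(1+2\eta)K/\sigma+C$ for large $N$. For each pattern $\alpha$, the Cameron--Martin formula yields
\begin{align*}
\PP(\mathcal P_{z_0})&=\EE\Big[\one_{\mathcal P_{z_0}}(X+\Phi)\,e^{-(X,\Phi)_X-\|\Phi\|_X^2/2}\Big]\\
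&\ge c\,e^{-(1+3\eta)^2K^2/2\sigma^2}\ \PP(\mathcal G_x,\ \alpha\text{ satisfies the conclusion of Lemma \ref{lem_surgery}}).
\end{align*}
Each site $z_0$ arises from a bounded number of pairs $(x,\alpha)$. Sum over these pairs and integrate over $a\in I$. By \eqref{eq_russo}, \eqref{eq_good} and Lemma \ref{lem_surgery},
\[
\frac d{dq}\EE T_q\ge c\,e^{-(1+3\eta)^2K^2/2\sigma^2}\qquad(0\le q\le q_0).
\]
Integrating over $q$ proves Proposition \ref{prop_gain}, and with it Theorem \ref{th_main}. \qed

\end{document}
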